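# An upper bound for the average size of the 6-Selmer group over a number field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any number field, the orders of the 6-Selmer groups of the elliptic curves of height at most $X$ add up to $O(X^{5/6+\epsilon})$. The exponent $5/6$ is best possible.

*Keywords:* elliptic curve, Selmer group, $E_8$-bundle, parahoric structure

## 1. Introduction

Selmer groups of elliptic curves are expected to be small for most curves. Bhargava and Shankar [4] conjectured that, for curves ordered by height, the average order of the $n$-Selmer group is the sum of the divisors of $n$. For squarefree $n$ this is also predicted by the model of Poonen and Rains [23].

Over $\mathbf Q$ the conjecture was proved for $n=2,3,4,5$ in [3,4]. Number fields are treated in [25], and the second moment for $n=2$ in [5]. All these proofs count lattice points in linear representations whose orbits describe genus one curves of degree at most five. Over function fields, every $n$ can be handled in the limit of large constant fields [15].

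No such representation is known for $n=6$. Since $\mathrm{Sel}_6=\mathrm{Sel}_2\times\mathrm{Sel}_3$, the question is how often the two factors are large together. Over $\mathbf Q$ one can combine the average for $n=3$ with a pointwise bound for $n=2$ such as that of [6], but this loses a positive power of the height. We know of no published estimate, over any number field, that avoids such a loss.

Here we obtain the conjectured exponent for $n=6$ over every number field. We replace the linear representation by the moduli stack of $\mu_6$-equivariant $E_8$-bundles on the curve $y^2=x^3+1$. Each elliptic curve $E$ gives such a bundle on which $E[6]$ acts, and Selmer elements give twists of it. These twists are bundles on the projective line with parahoric structure at three points. A bounded number of Hecke modifications removes the structure at one point, and bundles with two marked points can be counted by a volume computation.

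The counting step (Proposition 2) may be useful elsewhere. It weights each integral point by the reciprocal of the number of short vectors in its tangent lattice. With this weight, no separate analysis of cusps is needed.

Several ingredients come from earlier work. The family of bundles is a fixed locus in the slice of Friedman and Morgan [8] (see also [13]). It plays the part of the Kostant section in the work of Thorne [27] and Romano and Thorne [24], where torsion points are likewise identified with coinvariants of a root lattice. Selmer elements are viewed as maps to a stack in [14]. Counting bundles through their flags goes back to Harder [11], and tangent lattices of rational points were studied by Peyre [22]. Our modifications follow the numbers game of Mozes [19] in the looping case studied in [9].

## 2. Statement of main result

Let $k$ be a number field with adele ring $\mathbf A$. Its absolute values are normalized so that the product formula holds. Let $Z$ be the affine plane with the $\mathbf G_m$-action $c\cdot(a,b)=(c^4a,c^6b)$, and let $Z^\circ$ be the open set where $\Delta=4a^3+27b^2\neq0$. For $z=(a,b)\in Z^\circ$ put
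$$E_z:\ y^2=x^3+ax+b .$$

For $z\in Z^\circ(k)$, choose at each place $v$ an element $c_v\in k_v^\times$ of least absolute value with $|a|_v\le|c_v|_v^4$ and $|b|_v\le|c_v|_v^6$. This gives an idele $c$, and we set
$$\mathrm{Ht}(E_z)=|c|^{12}\ge1 .$$
The height depends only on the $k$-isomorphism class of $E_z$. For $k=\mathbf Q$ it is $\max(|a|^3,b^2)$, computed from a minimal integral pair.

**Theorem.** *Let $k$ be a number field and $\epsilon>0$. Then for $X\ge2$,*
$$\sum_{\mathrm{Ht}(E)\le X}\#\mathrm{Sel}_6(E/k)\ \ll_{k,\epsilon}\ X^{5/6+\epsilon},$$
*where $E$ runs over the isomorphism classes of elliptic curves over $k$.*

*Remarks.* i) The number of curves in the sum is $\asymp X^{5/6}$ (see [7]). So the exponent cannot be lowered, and the average order of $\mathrm{Sel}_6$ is $O(X^\epsilon)$. The same bound follows for the averages of $6^{\mathrm{rank}\,E(k)}$ and of the order of the 6-torsion of the Tate–Shafarevich group.

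ii) The Theorem falls short of the full conjecture. We prove neither that the average is $12$ nor that it is bounded.

iii) The construction uses an elliptic curve with an automorphism of order six fixing the origin. It has no evident analogue for $n\ge7$.

## 3. Proof

Let $G$ be the split group of type $E_8$, with Borel subgroup $B=TN$ and Weyl group $W$. We identify the characters and the cocharacters of $T$ with the root lattice $\Lambda$. The simple roots are $\alpha_1,\dots,\alpha_8$, the lowest root is $\alpha_0$, and $\rho$ is half the sum of the positive roots.

Let $C$ be the curve $y^2=x^3+1$ with origin $o$. The group $\mu=\mu_6$ acts on it by $(x,y)\mapsto(\zeta^2x,\zeta^3y)$. Let $\mathcal Y$ be the stack of $\mu$-equivariant $G$-bundles on $C$. It is smooth, with tangent space $H^1(C,\mathrm{ad}\,\mathcal P)^\mu$ at $\mathcal P$. Write $A(\mathcal P)$ for the $\mu$-fixed points in the identity component of the automorphism group of the underlying $G$-bundle. This is a normal subgroup of $\mathrm{Aut}_{\mathcal Y}(\mathcal P)$.

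**Proposition 1.** *There is a smooth morphism $Z\to\mathcal Y$, $z\mapsto\mathcal P_z$, defined over $\mathbf Q$ and factoring through $[Z/\mathbf G_m]$, with the following properties over $Z^\circ$.*

*(i) The groups $A_z=A(\mathcal P_z)$ form a finite étale group scheme isomorphic to $E_z[6]$. The index of $A_z$ in $\mathrm{Aut}_{\mathcal Y}(\mathcal P_z)$ is at most $\#W$.*

*(ii) The space $H^1(C,\mathrm{ad}\,\mathcal P_z)^\mu$ has dimension one, and $A_z$ acts trivially on it.*

*(iii) If $\mathcal P_z$ and $\mathcal P_{z'}$ are geometrically isomorphic, then so are $E_z$ and $E_{z'}$.*

**Proof.** Over $\mathbf C$, the moduli space of semistable $G$-bundles on $C$ is $(C\otimes\Lambda)/W$. We use two known descriptions of it.

The first is from [8]. The Levi subgroup $M$ obtained by removing the trivalent node is the group of triples in $GL_2\times GL_3\times GL_5$ with equal determinants. Let $\eta$ be the $M$-bundle given by the stable bundles of ranks $2,3,5$ with determinant $\mathcal O(o)$. Of the two opposite unipotent radicals belonging to $M$, let $R$ be the one for which $\mathfrak r(\eta)$ has negative degree. Then $S=H^1(C,R(\eta))$ is a fine moduli space. It is an affine space on which the centre $\mathbf G_m$ of $M$ acts with weights $1,2,2,3,3,4,4,5,6$. Its non-zero points give semistable $G$-bundles, and
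$$(S\setminus0)/\mathbf G_m\ \xrightarrow{\ \sim\ }\ (C\otimes\Lambda)/W. \tag{1}$$

The second is due to Pinkham, Looijenga and Mérindol (see [17,18]). Let $S'$ be the space of equations
$$y^2=x^3+s^6+x\sum_{i=1}^4f_is^{4-i}t^i+\sum_{j=2}^6g_js^{6-j}t^j,$$
where $f_i$ has weight $i$ and $g_j$ has weight $j$. A non-zero point defines a del Pezzo surface of degree one, with at most rational double points, which contains $C$ as the curve $t=0$. On its minimal resolution, the classes orthogonal to the canonical class form a lattice $K^\perp\cong\Lambda$. Restricting these classes to $C$ gives
$$(S'\setminus0)/\mathbf G_m\ \xrightarrow{\ \sim\ }\ (C\otimes\Lambda)/W. \tag{2}$$
The surface is smooth exactly when its image is *regular*, that is, killed by no root.

The three stable bundles arise from $\mathcal O(o)$ by repeated universal extensions by trivial line bundles. So they are defined over $\mathbf Q$ and are $\mu$-equivariant. By the Chinese remainder theorem we can twist them by characters of $\mu$ so that their determinants agree equivariantly. The space $S$ is built by successive extension from the groups $H^1$ of the graded pieces of $\mathfrak r(\eta)$, whose $H^0$ vanish. Hence $S$, its universal bundle, and the action of $\mathbf G_m\times\mu$ on both are defined over $\mathbf Q$. As $\mathbf G_m$ contracts $S$, we can choose rational coordinates in which this action is linear.

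Let $\mu$ act on $S'$ through $s\mapsto\zeta^{-1}s$. Both (1) and (2) are equivariant. Any eight of the nine weights are coprime, so the coordinate rings of $S$ and $S'$ are the Cox rings of the two quotients. We obtain a $\mathbf G_m$-isomorphism $S'\cong S$ over $\mathbf C$, unique up to $\mathbf G_m$. The two actions of $\mu$ therefore differ by a character $\mu\to\mathbf G_m$. We change the equivariant structure of $\eta$ by this character, so that they agree.

The fixed locus of $\mu$ in $S'$ consists of the surfaces
$$y^2=x^3+at^4x+bt^6+s^6, \tag{3}$$
and these are smooth exactly when $\Delta\ne0$. Thus $S^\mu$ is a plane over $\mathbf Q$ with weights $4,6$. Its non-regular locus is defined over $\mathbf Q$. After rescaling the rational coordinates, and changing $S'\cong S$ by an element of $\mathbf G_m(\mathbf C)$, we may therefore assume that these coordinates are $a,b$. We identify $S^\mu$ with $Z$ and let $\mathcal P_z$ be the restriction of the universal bundle.

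The three stable bundles are simple, and the bundle opposite to $\mathfrak r(\eta)$ is a sum of semistable bundles of positive degree. Hence
$$H^1(C,\mathfrak g(\eta))=H^1(C,\mathfrak r(\eta))\oplus H^1(C,\mathcal O).$$
The last summand has no $\mu$-invariants, so $Z\to\mathcal Y$ is smooth at the origin. By the $\mathbf G_m$-action it is smooth everywhere. Assertion (iii) follows from (1).

A semistable bundle $\mathcal P$ with regular class $\lambda$ is induced from the $T$-bundle $\lambda$. It satisfies $H^i(C,\mathrm{ad}\,\mathcal P)=\mathfrak t\otimes H^i(C,\mathcal O)$, and its automorphism group is an extension of the stabilizer of $\lambda$ in $W$ by $T$. The identity components of these groups form a torus over the regular part of $S$.

Where the stabilizer is trivial, the character lattice of this torus and the lattice $K^\perp$ are both the local system attached to the $W$-cover $C\otimes\Lambda$. This identification is $\mu$-equivariant. It extends from that dense open set to the whole regular part, which is smooth. So the character group of $A_z$ is the group of coinvariants $(K^\perp)_\mu$ of the surface (3).

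Now $K^\perp$ is the Mordell–Weil group of $y^2=x^3+ax+b+s^6$ over $\mathbf C(s)$. For $e=1,2,3$, the rational elliptic surface $y^2=x^3+ax+b+s^e$ has just one reducible fibre. It lies at infinity and has type $II^*$, $IV^*$, $I_0^*$ respectively. By the Shioda–Tate formula [26] the ranks are $0,2,4$. So a generator of $\mu$ has characteristic polynomial $\Phi_2^2\Phi_3^2\Phi_6$ on $K^\perp$, where $\Phi_n$ is the cyclotomic polynomial. This proves (ii), and shows that $(K^\perp)_\mu$ has order $2^2\cdot3^2=36$.

Specialization at $s=0$ gives a homomorphism $(K^\perp)_\mu\to E_z$. If $(x_0,0)$ has order two, it is the image of the section $(x_0,s^3)$. Suppose $(x_0,y_0)$ has order three, with tangent line $y=l(x)$. Then $x^3+ax+b-l(x)^2=(x-x_0)^3$, so this point is the image of the section $(x_0-s^2,\,l(x_0-s^2))$. Comparing orders gives $(K^\perp)_\mu\cong E_z[6]$. By the Weil pairing, $A_z\cong E_z[6]$ over $Z^\circ_{\mathbf C}$.

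The geometric monodromy group of $E_z[6]$ is $SL_2(\mathbf Z/6)$, whose centralizer in $GL_2(\mathbf Z/6)$ is $\{\pm1\}$. Over $\mathbf Q$ the two group schemes therefore differ by the quadratic character of some constant $d\in\mathbf Q^\times$. Taking $(d^2a,d^3b)$ as new coordinates gives (i). This proves Proposition 1.

We next set up the counting. Let $H=SL_m$, with Lie algebra $\mathfrak h$, and let $U$ be a smooth quasi-projective $H$-variety over $k$. By a *point* we mean a pair $(u,g)\in U(k)\times H(\mathbf A)$, taken modulo the left action of $H(k)$. A set of points is *bounded* if all the $g^{-1}u$ lie in one compact set $\Omega\subset U(\mathbf A)$.

Let $\mathcal E$ be an equivariant vector bundle on $U$. Choose continuous norms on it over $\Omega$. They are to be Euclidean or Hermitian at the infinite places, given by lattices at the finite places, and given by an integral model at almost all places. We normalize them by $\|\lambda x\|_v=|\lambda|_v\|x\|_v$. At a point $(u,g)$, the $k$-vector space $\mathcal E_u$ receives the norms $\|g_v^{-1}x\|_v$.

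Let $\deg\mathcal E$ be the logarithm of the Tamagawa volume of the unit ball in $\mathcal E_u(\mathbf A)$. Up to $O(1)$ it is independent of the choices, and it is additive in exact sequences and in tensor products of line bundles. For a line bundle, the unit ball contains $O(1+e^{\deg\mathcal E})$ rational vectors.

Take in particular the tangent space $V=T_uU$, with unit ball $D\subset V(\mathbf A)$ and subspace $V_0=\mathfrak hu$. Put
$$t(u,g)=\int_{V_0\backslash V_0(\mathbf A)}\#\bigl(V\cap(D+w)\bigr)\,dw,$$
where $dw$ has total mass one. This is the Haar measure of $D\cap\Gamma$ in the closed subgroup $\Gamma=V+V_0(\mathbf A)$.

Let $\frac12D$ be obtained by halving $D$ at the infinite places. Any translate of $\frac12D$ meets $\Gamma$ inside a $\Gamma$-translate of $D\cap\Gamma$. For a fixed idele $\lambda$, boundedly many such translates cover $\lambda D$. Hence
$$\mathrm{vol}\bigl(\Gamma\cap(x+\lambda D)\bigr)\ll_\lambda t(u,g)\qquad(x\in V(\mathbf A)). \tag{4}$$
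In particular, other choices of norms change $t$ by a bounded factor. The *mass* of a bounded set $\mathcal S$ of points is the upper integral
$$\mathfrak m(\mathcal S)=\int_{H(k)\backslash H(\mathbf A)}\ \sum_{u:\,(u,g)\in\mathcal S}\frac{dg}{t(u,g)} .$$

**Lemma 1.** *Let $\pi:U\to U'$ be smooth and equivariant, with relative tangent bundle $F$. On a bounded set of points,*
$$e^{\deg F}\,t(\pi u,g)\ \ll\ t(u,g)\ \ll\ \#(F_u\cap D)\ t(\pi u,g).$$

**Proof.** The differential maps $V$ onto $V'$ and $V_0$ onto $V_0'$. The body $\pi D$ lies between two fixed multiples of $D'$. Each fibre of $V\cap(D+w)\to V'\cap(\pi D+\pi w)$ has $O(\#(F_u\cap D))$ elements, by the covering argument above. This gives the upper bound.

For the lower bound, average (4), with $\lambda=1$, over $x\in F_u\backslash F_u(\mathbf A)$. The average of the left side is
$$\int_{V_0'\backslash V_0'(\mathbf A)}\ \sum_{y\in V'}\mathrm{vol}\bigl(D\cap\pi^{-1}(y+w')\bigr)\,dw' .$$
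The volume here is $\gg e^{\deg F}$ whenever $y+w'\in\pi(\frac12D)$. This proves the Lemma.

From now on $X$ is large and $\ell=\log X$. For $g\in H(\mathbf A)$ put $\|g\|=\prod_v\max_{i,j}(1,|g_{ij}|_v)$. A set of points depending on $X$ is called *admissible* if

- it is bounded, with $\Omega$ independent of $X$;
- each of its points has a representative with $\|g\|\le X^{O(1)}$;
- for each equivariant line bundle $\mathcal L$, we have $\deg\mathcal L=O_{\mathcal L}(\ell)$ on it.

We apply these notions to moduli of bundles. The stack $[C/\mu]$ is the projective line with three rational orbifold points $p_0,p_1,p_2$. For a triple $f$ of facets of the fundamental alcove, let $\mathrm{Bun}_f$ be the stack of $G$-bundles on $\mathbf P^1$ with parahoric structures of these types at the $p_i$. Equivariant bundles with given local types form such a stack [2,21]. So the image $Y$ of $Z\to\mathcal Y$ is an open substack of finite type in some $\mathrm{Bun}_f$.

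Write $\mathrm{Bun}_3$ for the stack with Iwahori structure at all three points. Write $\mathrm{Bun}_2$ for the stack with Iwahori structure at $p_0,p_2$ and no structure at $p_1$. We use the following standard facts.

(a) For each node $j$ of the affine Dynkin diagram at one of the three points, there is a forgetful $\mathbf P^1$-fibration $\pi_j$ from $\mathrm{Bun}_3$. Its relative tangent bundle $F_j$ is attached to the root $\alpha_j$ and the $T$-torsor at that point. For nodes at the same point, $F_i$ has degree $(\alpha_i,\alpha_j)$ on the fibres of $\pi_j$.

(b) The map $\mathrm{Bun}_3\to\mathrm{Bun}_f$ is smooth and proper. Its fibres are flag varieties of reductive groups, whose simple roots form a set $J$ of nodes. Its relative tangent bundle is filtered by the line bundles attached to the positive roots of these groups. For $\mathrm{Bun}_2$, the set $J$ consists of the nodes $1,\dots,8$ at $p_1$.

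(c) By the Birkhoff decomposition, the geometric points of $\mathrm{Bun}_2$ are indexed by the affine Weyl group. Each has a representative over $k$ whose automorphism group is a semidirect product of $T$ and a unipotent group [12, §1]. An open substack of finite type contains only finitely many of them.

(d) An open substack of finite type in $\mathrm{Bun}_f$ becomes a smooth quasi-projective variety when the bundles are trivialized to sufficiently high order $n$ at a fourth point ([28, §3], [1, §2]).

In (d), embed the group $G(k[\varpi]/\varpi^n)$ in some $H=SL_m$ and induce. The substack then has the form $[U/H]$, with $U$ smooth and quasi-projective. We call $n$ the *level*. One level serves for any finite collection of such substacks, compatibly with the forgetful maps.

**Lemma 2.** *If $[U/H]$ is open in $\mathrm{Bun}_2$ and $\mathcal S$ is admissible, then $\mathfrak m(\mathcal S)\ll\ell^{O(1)}$.*

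**Proof.** By (c) we may restrict $u$ to one orbit $O=Hu_0$, with $u_0\in U(k)$. Its stabilizer $Q$ is connected, split and solvable, of rank $8$.

Embed $U$ equivariantly in a projective space. If $\|g\|\le X^{O(1)}$, the logarithmic Weil height of $u$ is $\deg\mathcal O(1)+O(\ell)=O(\ell)$. The map $H\to O$ has Zariski local sections, so $u=\gamma u_0$ with $\gamma\in H(k)$ and $\|\gamma\|\le X^{O(1)}$. Thus every point has a representative $(u_0,g)$ with $\|g\|\le X^{\beta}$, for some constant $\beta$.

We have $t(u_0,g)\ge\mathrm{vol}(D\cap V_0(\mathbf A))$. Up to a constant, this is a product of local volumes $\omega_v(g_v)$, taken with respect to a fixed basis of $V_0=\mathfrak h/\mathfrak q$. Let $\tau_v$ be the measure on $O(k_v)$ that gives volume one to the unit ball in each tangent space of $O$. The fibres of $g\mapsto g^{-1}u_0$ are the cosets $Qg$. Identifying $T_gH$ with $\mathfrak h$ by right translation, we find
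$$dg_v/\omega_v(g_v)=d_rq_v\,d\tau_v, \tag{5}$$
where $d_rq_v$ is right Haar measure on $Q(k_v)$. In forming the adelic product we multiply $d_rq_v$ by the convergence factor $(1-1/\mathrm Nv)^{-8}$, and divide $\tau_v$ by it.

If $\|g\|$ and $\|qg\|$ are at most $X^\beta$, then $\log|\chi(q)|=O(\ell)$ for each character $\chi$ of $Q$. So each fibre contributes $O(\ell^8)$ to the integral over $Q(k)\backslash H(\mathbf A)$.

It remains to integrate over the base. If $\mathrm Nv>X^\beta$, then $g_v\in H(\mathcal O_v)$, and by (5) the local factor is $\mathrm{vol}\,H(\mathcal O_v)\le1$. At the other places we bound it by $\tau_v(O(k_v)\cap\Omega_v)$.

Let $r=\dim O$. In an affine chart of $U$, the measure $\tau_v$ is bounded by a sum of pull-backs of Haar measure under projections to $r$ coordinates (compare [20]). These projections have bounded degree where they are étale. Hence every local factor is finite, and for almost all $v$ a residue disc contributes $O(\mathrm Nv^{-r})$.

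The discs reducing into $O$ contribute $1+O(1/\mathrm Nv)$ in total, since $O=H/Q$. Only $O(\mathrm Nv^{r-1})$ discs reduce into the boundary of $O$. So the integral over the base is
$$\ll\prod_{\mathrm Nv\le X^\beta}\bigl(1+O(1/\mathrm Nv)\bigr)\ll\ell^{O(1)} .$$
This proves the Lemma.

For a point over $\mathrm{Bun}_3$ write $d_j=\deg F_j$. Using the nodes at $p_1$, define $\nu\in\Lambda\otimes\mathbf R$ by $(\alpha_i,\nu)=d_i$ for $1\le i\le8$. By (a), also $(\alpha_0,\nu)=d_0+O(1)$.

**Lemma 3.** *Let $(u,g)$ vary in a bounded set of points over $\mathrm{Bun}_3$. In each statement $g$ is kept fixed, and the constants are uniform.*

*(i) The fibre of $\pi_j$ through $u$ has a rational point with $d_j\le O(1)$. The values of $d_j$ at two distinct rational points have sum at least $-O(1)$. The number of rational points with $d_j\le d$ is $O(1+e^d)$.*

*(ii) Let $\delta>0$. The fibre of $\mathrm{Bun}_3\to\mathrm{Bun}_2$ through $u$ has*
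$$\ll_\delta\ \max_{w\in W}\ e^{(\rho+(1+\delta)w\rho,\ \nu_0)}$$
*rational points with $|\nu-\nu_0|\le1$.*

**Proof.** The fibres have a rational point, so they are $\mathbf P^1$ and $B\backslash G$. Outside a fixed finite set of places their norms come from smooth models, and so are translates of the standard norms. At the remaining places the same holds up to a bounded factor, by compactness.

In (i) we thus have $d_j(kx)=2\log\prod_v\|\gamma_vx\|_v-\log|\det\gamma|+O(1)$ for some $\gamma\in GL_2(\mathbf A)$. The first two assertions are Minkowski's theorem and Hadamard's inequality. Every line with $d_j\le d$ has a non-zero vector in one adelic ball of volume $O(e^d)$. If the rational vectors in such a ball span $k^2$, their number is bounded by a constant times its volume. This gives the third assertion.

For (ii), let $I:G(\mathbf A)\to\Lambda\otimes\mathbf R$ be the logarithm of the torus part in the Iwasawa decomposition. For some $\gamma\in G(\mathbf A)$ we have $\nu=-I(x\gamma)+O(1)$ at $x\in B(k)\backslash G(k)$. Let $\phi$ be the characteristic function of the set where $|I+\nu_0|$ is at most a large constant.

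We may take $\gamma$ in a Siegel set, with torus part $a$ satisfying $(\alpha_i,I(a))\ge-O(1)$. For $y$ in a compact fundamental set for $N(k)\backslash N(\mathbf A)$, the element $\gamma^{-1}ya$ stays in a compact set. So the number in question is at most
$$\int_{N(k)\backslash N(\mathbf A)}\sum_x\phi(xya)\,dy=\sum_{w\in W}\ \int_{(N\cap wNw^{-1})(\mathbf A)\backslash N(\mathbf A)}\phi(w^{-1}ya)\,dy .$$

In the term belonging to $w$, take $\lambda=-(1+\delta)w^{-1}\rho$ and use $\phi\ll e^{(\lambda+\rho,\,\nu_0+I)}$. We have $(\lambda,\alpha)>1$ whenever $\alpha>0$ and $w\alpha<0$. So the resulting intertwining integral converges, by the Gindikin–Karpelevich formula [16], and the term is
$$\ll_\delta e^{(\lambda+\rho,\nu_0)}\,e^{(w\lambda+\rho,\,I(a))}.$$
The last factor is $e^{-\delta(\rho,I(a))}\ll1$. Since $-1\in W$, this proves the Lemma.

Let $s_j$ be the linear reflection in $\alpha_j$, for $0\le j\le8$.

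**Lemma 4.** *There is an absolute constant $r_0$ with the following property. For every $\nu_0\in\Lambda\otimes\mathbf R$ there are nodes $j_1,\dots,j_r$, with $r\le r_0$, such that the vectors $\nu_i=s_{j_i}\nu_{i-1}$ satisfy $(\alpha_{j_i},\nu_{i-1})\ge0$ for all $i$, and $\nu_r$ is dominant.*

**Proof.** Choose $w\in W$ with $w^{-1}\nu_0$ dominant. Let $j_1,\dots,j_r$ be a reduced word for the element $y:x\mapsto wx-w\rho$ of the affine Weyl group. Then $r$ is bounded and $\nu_r=w^{-1}\nu_0$.

The root $\beta=s_{j_1}\cdots s_{j_{i-1}}\alpha_{j_i}$ is the gradient of an affine root which is positive on the fundamental alcove and negative on its image under $y$. Evaluating at $0$ and $y(0)$ gives $(\beta,w\rho)\ge0$. So $w^{-1}\beta$ is positive, and $(\alpha_{j_i},\nu_{i-1})=(\beta,\nu_0)\ge0$. This proves the Lemma.

**Proposition 2.** *Let $\epsilon,C_0>0$, and let $\mathcal U$ be an open substack of finite type in $\mathrm{Bun}_3$. At every sufficiently large level, each admissible set $\mathcal S$ of points over $\mathcal U$ with $|\nu|\le C_0\ell$ satisfies $\mathfrak m(\mathcal S)\ll X^\epsilon$.*

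**Proof.** Let $\delta>0$ be small in terms of $\epsilon$ and $C_0$. Put $\theta=\delta/4^{r_0+1}$ and $r_1=r_0(\lceil3C_0^2/\theta^2\rceil+1)$. Enlarge $\mathcal U$ a total of $r_1$ times, each time adding all fibres of $\pi_0,\dots,\pi_8$ that meet it. Then add the fibres over its image in $\mathrm{Bun}_2$. The result is still of finite type. We take a level that serves for it and for its images. Implied constants may depend on this level, except where stated.

Suppose that $d_j\ge0$ at $(u,g)$. The *move at $j$* replaces $u$ by a rational point $u'$ with least $d_j$ in the same fibre of $\pi_j$. Call the old and new values $d$ and $d'$. By Lemma 3(i),
$$-d-O(1)\le d'\le O(1). \tag{6}$$

If an equivariant line bundle $\mathcal L$ has degree $e$ on the fibres, then $\mathcal L^2\otimes F_j^{-e}$ comes from the base. So the move changes $\deg\mathcal L$ by $e(d'-d)/2+O(1)$. Since $\pi_j$ is proper, moves preserve admissibility. We also obtain
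$$\nu'=s_j\nu+\tfrac12(d+d')\alpha_j+O(1),\qquad|\nu'|^2=|\nu|^2-\tfrac12(d^2-d'^2)+O(\ell). \tag{7}$$
By Lemmas 1 and 3(i), the rational points of one fibre with $0\le d_j\ll\ell$ satisfy
$$\sum_u\frac1{t(u,g)}\ \ll\ \frac1{t(\pi_ju',g)}\sum_ue^{-d_j(u,g)}\ \ll\ \frac{\ell}{t(u',g)} . \tag{8}$$

We claim that at most $r_1$ moves take any point of $\mathcal S$ to a point with
$$|\nu|\le2C_0\ell,\qquad(\alpha_i,\nu)\ge-\delta\ell\quad(1\le i\le8). \tag{9}$$
We proceed in rounds. In a round, apply Lemma 4 to the current $\nu$ and go through $j_1,\dots,j_r$. Make the move at $j_i$ if the current $d_{j_i}$ is non-negative, and otherwise do nothing.

If some move has $d+d'>\theta\ell$, we end the round there and start a new one. By (6) and (7), such a round lowers $|\nu|^2$ by at least $\theta^2\ell^2/3$. This can happen at most $3C_0^2/\theta^2$ times.

Consider a round in which it does not happen. Let $e_i$ be the distance after step $i$ between the current vector and the vector $\nu_i$ of Lemma 4. If the move is made, (7) gives $e_i\le e_{i-1}+\theta\ell$. If it is not made, then $0\le(\alpha_{j_i},\nu_{i-1})\le\sqrt2\,e_{i-1}+O(1)$, so $e_i\le3e_{i-1}+O(1)$. Hence $e_r\le3^{r_0}\theta\ell$. As $\nu_r$ is dominant, this proves the claim.

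There are only boundedly many sequences of at most $r_1$ nodes. So (8) gives $\mathfrak m(\mathcal S)\ll\ell^{r_1}\mathfrak m(\mathcal S_1)$, where $\mathcal S_1$ is admissible and satisfies (9).

Let $\mathcal S_2$ be the image of $\mathcal S_1$ over $\mathrm{Bun}_2$; it is again admissible. By (b), the relative tangent bundle has degree $(2\rho,\nu)+O(1)$. Since $\rho-w\rho$ is a sum of positive roots, the bound of Lemma 3(ii) is $\ll e^{(2\rho,\nu_0)}X^{C_1\delta}$ in the region (9). Here $C_1$ depends only on $C_0$. That region is covered by $O(\ell^8)$ unit balls. The lower bound in Lemma 1 now gives
$$\mathfrak m(\mathcal S_1)\ll\ell^8X^{C_1\delta}\,\mathfrak m(\mathcal S_2).$$
We take $C_1\delta<\epsilon$ and apply Lemma 2. This proves Proposition 2.

We now turn to the Theorem. Write $Y=[U/H]$, at a level to be fixed at the end. A $\mathbf G_m$-equivariant vector bundle on $Z$ is trivial, with a linear action. So the morphism of Proposition 1 lifts to $\sigma:Z\to U$ with
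$$\sigma(c\cdot z)=\kappa(c)\sigma(z)$$
for a cocharacter $\kappa$ of $H$. The map $H\times Z\to U$ is smooth, and $\dim U=\dim H+1$ by Proposition 1. In particular $\sigma$ is not constant, so $\kappa$ is not trivial. For $z\in Z^\circ$, the group $A_z$ lies in the stabilizer of $\sigma(z)$.

Fix a finite set $\Sigma$ of places, containing the infinite places and those above $6$. We take it so large that all these data extend to smooth models outside $\Sigma$, with $A_z$ finite étale over $Z^\circ$.

Let $E=E_z$ have height at most $X$, with idele $c$ as in Section 2, and put $z_v=c_v^{-1}\cdot z$. The adele $(z_v)$ lies in a fixed compact set. The group of idele classes of norm one is compact. So after scaling $z$ by $k^\times$ we may assume
$$\prod_v\max(|c_v|_v,|c_v|_v^{-1})\ll X^{1/12},\qquad\prod_v\max(1,|\Delta(z_v)|_v^{-1})\ll X. \tag{10}$$
The second bound is the product formula for $\Delta(z)$.

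Let $\Sigma_E$ consist of $\Sigma$ and the places where $\Delta(z_v)$ is not a unit. Let $\mathrm{Sel}'(E)$ be the group of Selmer classes that are trivial at every place of $\Sigma_E$. By (10) and the divisor bound,
$$[\mathrm{Sel}_6(E):\mathrm{Sel}'(E)]\le\prod_{v\in\Sigma_E}\#\bigl(E(k_v)/6E(k_v)\bigr)\ll X^\epsilon. \tag{11}$$

Take $\xi\in\mathrm{Sel}'(E)\subset H^1(k,A_z)$. Since $H^1(k,H)$ is trivial, $\xi$ is represented by $\tau\mapsto h^{-1}\tau(h)$ for some $h\in H(\bar k)$. Then $u=h\sigma(z)$ lies in $U(k)$. We define $g\in H(\mathbf A)$ by
$$g_v=h\,a_v\,\kappa(c_v)\,b_v^{-1}, \tag{12}$$
with the following choices.

For $v\in\Sigma_E$, put $b_v=1$ and choose $a_v\in A_z(\bar k_v)$ with $ha_v\in H(k_v)$. This is possible because $\xi$ is trivial at $v$.

For $v\notin\Sigma_E$, put $a_v=1$. Conjugating the cocycle by $\kappa(c_v)$ gives an unramified cocycle with values in $A_{z_v}\subset H(\mathcal O_v^{\rm ur})$. By Lang's theorem it has the form $b_v^{-1}\tau(b_v)$ with $b_v\in H(\mathcal O_v^{\rm ur})$.

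In both cases $g_v\in H(k_v)$ and $g_v^{-1}u=b_v\sigma(z_v)$. So the points $(u,g)$ form a bounded set. We need three facts about them.

First, *boundedly many pairs $(E,\xi)$ give the same orbit $H(k)u$.* By Proposition 1(iii), the orbit determines $E$ up to twist. It also determines the Galois module $A_z=E[6]$, because twisting by a cocycle in the abelian group $A_z$ does not change that group. Automorphisms of $E$ act faithfully on $E[6]$. So two such twists become isomorphic over $k(E[6])$, a field of bounded degree, and this leaves boundedly many curves. For a given curve, the fibres of $H^1(k,A_z)\to H^1(k,\mathrm{Aut}_{\mathcal Y}\mathcal P_z)$ have at most $\#W$ elements.

Second, we claim that
$$t(u,g)\ll X^{5/6}. \tag{13}$$
Here $V_0\cong\mathfrak h$, and up to a constant
$$t(u,g)=\sum_{y\in V/V_0}\ \prod_v\mathrm{vol}\bigl(D_v\cap(y+V_0(k_v))\bigr),$$
with volumes taken from an invariant volume form on $\mathfrak h$. By Proposition 1(ii), $h$ identifies the lines $V/V_0$ at $\sigma(z)$ and at $u$ over $k$.

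Under this identification the local factors at $(u,g)$ equal those at $(\sigma(z),\kappa(c))$. For $v\in\Sigma_E$ this follows by translating by $ha_v$. At the other places the factor is determined by two lattices, namely $D_v\cap V_0(k_v)$ and the image of $D_v$ in $(V/V_0)(k_v)$. These can be compared after an unramified extension, where $b_v$ is integral. So it suffices to prove (13) for $(\sigma(z),\kappa(c))$.

Let $\mathfrak h_0$ be a $\kappa$-stable complement in $\mathfrak h$ to the tangent line of $\kappa$. The differential of $H\times Z\to U$ identifies $\mathfrak h_0\oplus k^2$ with the tangent space of $U$ along all of $\sigma(Z)$. Under this identification, $V_0=\mathfrak h_0\oplus k(4a,6b)$. The body $D$ is comparable to the product of two standard balls, moved by $\mathrm{Ad}\,\kappa(c)$ and by $c$ respectively.

The first ball has volume $\asymp1$, since $\mathrm{Ad}\,\kappa$ has determinant one on $\mathfrak h_0$. Any translate of the second contains $O(|c|^4|c|^6)$ points of $k^2$. As $|c|^{10}\le X^{5/6}$, this proves (13).

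Third, let $\mathcal E$ be a vector bundle on $Y$. We claim that
$$\prod_v\|g_v^{-1}x\|_v\gg X^{-C(\mathcal E)}\qquad(0\ne x\in\mathcal E_u), \tag{14}$$
*with an exponent that does not depend on the level.* Trivialize the pull-back of $\mathcal E$ to $Z$ equivariantly. The matrix entries of the action of $A_z$ are integral over $k[a,b,\Delta^{-1}]$. So at $z_v$ they are bounded in terms of a fixed power of $|\Delta(z_v)|_v^{-1}$.

The Galois conjugates of the vector $h^{-1}x$ lie in its $A_z$-orbit. By (12), the $v$-adic size of each conjugate is therefore at most
$$e_v\,\Bigl(\max(|c_v|_v,|c_v|_v^{-1})\,\max(1,|\Delta(z_v)|_v^{-1})\Bigr)^{C'}\ \|g_v^{-1}x\|_v .$$
Here $C'$ depends only on $\mathcal E$, and the $e_v$ are constants, almost all equal to one. The product formula and (10) give (14).

Now replace each $(u,g)$ by all the points $(u,gg')$, with $g'$ in a fixed compact neighbourhood of the identity in $H(\mathbf A)$. Call the resulting set $\mathcal S_Y$. It is bounded, and (13) and (14) still hold on it. Stabilizers have bounded order, so each orbit $H(k)u$ contributes a set of measure $\gg1$. The first two facts give
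$$\sum_{\mathrm{Ht}(E)\le X}\#\mathrm{Sel}'(E)\ll X^{5/6}\,\mathfrak m(\mathcal S_Y). \tag{15}$$

The set $\mathcal S_Y$ is admissible. Indeed, (14) for a line bundle and its dual bounds the degree. For the standard representation of $H$, (14) and reduction theory give a representative with $\|g\|\le X^{O(1)}$.

It remains to lift $\mathcal S_Y$ to the inverse image $\mathcal U$ of $Y$ in $\mathrm{Bun}_3$. We first show that the fibre over $u$ has a rational point. Vector bundles on the classifying stack of $\mu_e$ are sums of line bundles. So at each orbifold point $\eta$ reduces to a split maximal torus, and the fibre over $\mathcal P_0$ has a rational point. By smoothness and the $\mathbf G_m$-action, the fibre over every $\mathcal P_z$ has points over every $k_v$.

Hence the fibre over $u$ has points at the places of $\Sigma_E$. It has points at the other places by Lang's theorem and Hensel's lemma. Flag varieties of reductive groups satisfy the Hasse principle [10], so it has a point over $k$.

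Let $F$ be the relative tangent bundle of $\mathcal U\to Y$. Above each point of $\mathcal S_Y$ choose a rational point with least $\deg F$; one exists by Northcott's theorem. These points form a bounded set $\mathcal S$. For $j\in J$, the bundle $\det F$ has degree two on the fibres of $\pi_j$, so $\deg F-d_j$ is constant up to $O(1)$ along them. Minimality and Lemma 3(i) give
$$d_j\le O(1)\qquad(j\in J). \tag{16}$$
By (b), $F$ is then filtered by line bundles of degree at most $O(1)$. The upper bound in Lemma 1 gives
$$\mathfrak m(\mathcal S_Y)\ll\mathfrak m(\mathcal S). \tag{17}$$

The bundle $\det F$ is generated by its sections on the fibres. It is thus a quotient of the pull-back of a vector bundle on $Y$. Applying (14) to the dual of that bundle gives $\deg F\ge-O(\ell)$. Up to $O(1)$, $\deg F$ is a combination of the $d_j$, $j\in J$, with positive coefficients. With (16) this gives $d_j=O(\ell)$ for $j\in J$.

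A positive power of any line bundle on $\mathcal U$ is a product of powers of these $F_j$ and a line bundle from $Y$. So $\mathcal S$ is admissible, and $|\nu|\le C_0\ell$ on it for large $X$. The exponents in (14) do not depend on the level, so neither does $C_0$.

We may therefore choose the level as in Proposition 2 for $\epsilon$, $C_0$ and $\mathcal U$. Then $\mathfrak m(\mathcal S)\ll X^\epsilon$. Together with (11), (15) and (17) this gives
$$\sum_{\mathrm{Ht}(E)\le X}\#\mathrm{Sel}_6(E/k)\ll X^{5/6+2\epsilon},$$
which proves the Theorem.
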